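\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\ba}{\mathbf a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\newcommand{\pom}{\partial\Omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability of elliptic and $p$-harmonic measures]{Rectifiability of elliptic and $p$-harmonic measures under a sharp square Dini condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on an arbitrary open subset of $\R^{n+1}$, $n\ge1$, elliptic measure and $p$-harmonic measure, $1<p<\infty$, are rectifiable on every set of finite $\HH^n$ measure on which they are absolutely continuous, provided that the mean oscillation of the coefficients is square Dini at almost every point of that set. For every $n$ and $p$ the square Dini condition is optimal. The proof uses no singular integrals.
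\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It was proved in \cite{HMMTV}, later merged with \cite{AMT} into \cite{AHM}, that harmonic measure on an arbitrary domain is rectifiable on any set of finite $\HH^n$ measure on which it is absolutely continuous. Here we extend this theorem to equations of $p$-Laplace type, and we determine how much continuity of the coefficients it requires.

Let $n\ge1$ and $1<p<\infty$. Let $A$ be a measurable real matrix function on $\R^{n+1}$ with $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$, symmetric if $p\ne2$. We consider the equation
\begin{equation}\label{eq}
\dv\ba(A,\nabla u)=0,\qquad \ba(A,\xi)=(A\xi\cdot\xi)^{\frac{p-2}2}A\xi .
\end{equation}
Let $\Omega$ and $O$ be open sets. Suppose that $0\le u\in W^{1,p}_{\rm loc}(O)$ solves \eqref{eq} in $\Omega\cap O$ and vanishes off $\Omega$, in the sense that $\varphi u\in W_0^{1,p}(\Omega)$ for all $\varphi\in C_c^\infty(O)$. Then $u$ is a subsolution in $O$, and
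$$\omega=\dv\ba(A,\nabla u)$$
is a Radon measure on $\pom\cap O$. For $A=I$ it is the $p$-harmonic measure associated with $u$. For $p=2$, if $u$ is the Green function of a bounded domain and $O$ is the complement of its pole, $\omega$ is the elliptic measure of $\dv A^T\nabla$. We write
$$\alpha(x,r)^2=\fint_{B(x,r)}\Big|A-\fint_{B(x,r)}A\Big|^2 .$$

\begin{theorem}\label{t1}
Let $E\subset\pom\cap O$ be a Borel set with $\HH^n(E)<\infty$ and $\omega|_E\ll\HH^n$. Suppose that
\begin{equation}\label{dini}
\int_0^1\alpha(x,r)^2\,\frac{dr}r<\infty\qquad\text{for $\omega$-a.e.\ $x\in E$.}
\end{equation}
Then $\omega|_E$ is $n$-rectifiable: countably many Lipschitz graphs cover $\omega$-almost all of $E$.
\end{theorem}

Nothing is assumed about $\Omega$, and $A$ need not be continuous. The condition \eqref{dini} cannot be improved.

\begin{theorem}\label{t2}
Let $n\ge1$ and $1<p<\infty$. Let $\theta>0$ be nondecreasing on $(0,\infty)$, with $r^{-1/4}\theta(r)$ nonincreasing and $\int_0^1\theta(r)^2\,dr/r=\infty$. There are $\Omega$, $u$ and a symmetric $A$ as above, with $|A(x)-A(y)|\le\theta(|x-y|)$, and a compact purely $n$-unrectifiable set $E\subset\pom$, such that $0<\HH^n(E)<\infty$ and $\omega|_E\approx\HH^n|_E$. If $p=2$, then $\omega$ can be taken to be the elliptic measure of a bounded NTA domain.
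\end{theorem}

When the complement of $\Omega$ is thick, only the oscillation of $A$ on Whitney balls of $\Omega$ matters. Put $d_\Omega=\dist(\cdot,\pom)$. The capacity density condition (CDC) means that $\operatorname{cap}_p(\overline{B(x,r)}\setminus\Omega,B(x,2r))\gtrsim r^{n+1-p}$ for all $x\in\pom$ and all small $r$.

\begin{theorem}\label{t3}
If $\Omega$ satisfies the CDC, then in Theorem \ref{t1} one may replace \eqref{dini} by
$$\int_{\Omega\cap O'}\alpha\big(y,d_\Omega(y)/2\big)^2\,\frac{dy}{d_\Omega(y)}<\infty\qquad\text{for every compact }O'\subset O.$$
\end{theorem}

This covers the Dahlberg--Kenig--Pipher (DKP) operators of \cite{KP}, with any Carleson constant, on any open set with Ahlfors regular boundary.

The theorem of \cite{HMMTV,AHM} answered a question of Bishop \cite{Bi}; see \cite{To} for a recent survey. Its proof passes through the Riesz transform and the work of Nazarov, Tolsa and Volberg \cite{NTV1,NTV2}. Along the same route, Prat, Puliatti and Tolsa \cite{PPT} treated H\"older coefficients. The best previous result that we know is due to Merlo, Mourgoglou and Puliatti \cite{MMP}. It concerns $p=2$, $n\ge2$ and Wiener regular domains, and assumes $\int_0^1w_A(r)\log(1/r)\,dr/r<\infty$, where $w_A(r)$ is the supremum of the $L^1$ mean oscillation of $A$ over balls of radius $r$. Since $\alpha^2\lesssim w_A$, Theorem \ref{t1} contains this result, and needs no logarithm. For the moduli of continuity $(\log1/r)^{-s}$, the hypothesis of \cite{MMP} asks for $s>2$, while Theorems \ref{t1} and \ref{t2} show that the exact range is $s>1/2$.

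Other antecedents assume more about the domain. For $p\ne2$, Hofmann, Le, Martell and Nystr\"om \cite{HLMN}, building on Lewis and Vogel \cite{LV}, obtained uniform rectifiability from Ahlfors regularity and the weak-$A_\infty$ property. To our knowledge Theorem \ref{t1} is new already for the $p$-Laplacian. Rough coefficients on uniform domains are studied in \cite{ABHM,AM,TZ}, and DKP operators on such domains in \cite{HMMTZ}. Without connectivity, \cite{AGMT,CHM} use a stronger, $L^1$ Carleson condition. Several of these works are quantitative; we prove no quantitative statement here. In the negative direction, David and Mayboroda \cite{DM} found operators with measurable coefficients whose elliptic measure is comparable to length on the four corner Cantor set. The square Dini threshold first appeared in the opposite problem, that of absolute continuity on a smooth boundary, in the work of Fabes, Jerison and Kenig \cite{FJK}.

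We note that elliptic measure on the boundary of an unbounded domain is an increasing limit of elliptic measures of bounded subdomains. So Theorem \ref{t1} applies to it too, and the theorem of \cite{HMMTV} is the case $p=2$, $A=I$.

Let us describe the proof. We consider the largest normal flux $k_*$ of a half-space solution that arises as a blow-up of $u$. Near a place where $k_*$ is almost attained, the deficit of the flux is almost nonnegative, and it controls the flatness of $u$. It also has a mean value property, up to errors that are \emph{quadratic} in $\nabla^2u$ and in the oscillation of $A$. Hence it stays small down to the boundary along most lines, which produces a Lipschitz graph. Several ingredients are borrowed. The use of an extremal slope goes back to \cite{AC,LV}. The linearization is modeled on De Silva's \cite{DS}, and inf-convolutions come from the theory of viscosity solutions \cite{CIL}. Integration by parts against the Green function is in the spirit of \cite{KP,HLMN,HMMTZ}. Extremal blow-ups in arbitrary domains also occur, for a different purpose, in \cite{BaJ}. The counterexample adds a feedback rule to the classical combination of Riesz products and quasiconformal maps \cite{CFK,FJK}.

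\section{Preliminaries}

We put $N=n+1$ and $x=(x',x_N)$. The field $\ba$ is smooth for $\xi\ne0$, odd and $(p-1)$-homogeneous in $\xi$, and $D_\xi\ba\,\zeta\cdot\zeta\approx|\xi|^{p-2}|\zeta|^2$.

We use freely the comparison principle, Harnack's inequality, H\"older continuity of solutions, and local boundedness and Caccioppoli's inequality for nonnegative subsolutions \cite{HKM}. A subsolution $u$ is always represented by $u(x)=\operatorname{ess\,lim\,sup}_{y\to x}u(y)$, which is quasicontinuous. If $u\ge0$, its Riesz measure $\mu=\dv\ba(A,\nabla u)$ satisfies
\begin{equation}\label{cacc}
\mu(B(x,r))\lesssim r^n\Big(\fint_{B(x,2r)}(u/r)^p\Big)^{1-1/p}.
\end{equation}
For constant $A$, bounded solutions satisfy interior $C^{1,\gamma}$ estimates \cite{Di,Tol}. They are smooth, with Schauder estimates, wherever the gradient is bounded away from zero.

Let
$$W^\mu(x,r)=\int_0^r\Big(\frac{\mu(B(x,t))}{t^n}\Big)^{\frac1{p-1}}dt.$$
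Kilpel\"ainen and Mal\'y \cite[Theorem 1.6]{KM} proved that if $p\le N$ and $g\ge0$ is a lower semicontinuous supersolution in $B(x,3r)$, with $\mu=-\dv\ba(A,\nabla g)$, then
\begin{equation}\label{km}
g(x)\lesssim\inf_{B(x,r)}g+W^\mu(x,2r).
\end{equation}

Put $\EE(\xi,\zeta)=(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2$. Then $|\xi|^p\lesssim|\zeta|^p+\EE(\xi,\zeta)$, and
$$(\ba(A,\xi)-\ba(A',\zeta))\cdot(\xi-\zeta)\ge c\,\EE(\xi,\zeta)-C|A-A'|^2\min(|\xi|,|\zeta|)^p .$$
Indeed, assume $|\zeta|\le|\xi|$ and insert $\ba(A,\zeta)$. Monotonicity gives $c\,\EE$, with a remainder at most $C|A-A'||\zeta|^{p-1}|\xi-\zeta|$. The remainder is at most $CT^{1-p}\EE$ if $|\xi|>T|\zeta|$, and at most $C_T|A-A'||\zeta|^{p/2}\EE^{1/2}$ otherwise.

Consequently, if $0\le u\le M$ is a subsolution in a ball $B$, and $h\in u+W^{1,p}_0(B)$ solves the equation with coefficients $A'$, testing with $u-h$ gives
\begin{equation}\label{comp}
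\int_B\EE(\nabla u,\nabla h)\lesssim M\mu(B)+\int_B|A-A'|^2\min(|\nabla u|,|\nabla h|)^p .
\end{equation}
For gradients bounded in $L^p$, smallness of the left side implies smallness of $\|\nabla u-\nabla h\|_p$.

\begin{lemma}\label{lwolff}
Let $u\ge0$ be a subsolution near $\overline{B(x,4r)}$, with $u(x)=0$, and let $M(t)=\sup_{B(x,t)}u$. If $M(4r)\le TM(r)$, then $M(r)\le C(T)\,W^\mu(x,4r)$.
\end{lemma}

\begin{proof}
We may assume $x=0$ and $r=M(1)=1$. Write $B_t=B(0,t)$ and suppose that $W=W^\mu(0,4)$ is very small. Let $h\in u+W_0^{1,p}(B_3)$ solve \eqref{eq}. Then $u\le h\le T$, so $h\ge c$ in $B_1$ by Harnack's inequality. By \eqref{comp}, $\|u-h\|_{W^{1,p}(B_3)}\to0$ as $W\to0$. If $p>N$, this contradicts $u(0)=0$. If $p\le N$, take $t<1/3$ and $m=\sup_{B_{3t}}h$, and apply \eqref{km} to $m-u$:
$$c\le m\lesssim\operatorname{osc}_{B_{3t}}h+\fint_{B_t}(h-u)+W .$$
This is impossible if first $t$ and then $W$ are small enough.
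\end{proof}

\begin{lemma}\label{lfreeze}
Let $0\le u\le M$ be a subsolution in $W^{1,p}(B_1)$ and let $A_0=\fint_{B_1}A$. There is a solution $h$ of the equation with matrix $A_0$ in $B_{1/2}$ such that $0\le h\le M$ and
$$\int_{B_{1/2}}\EE(\nabla u,\nabla h)\lesssim M^p\alpha(0,1)^2+M\mu(B_1).$$
\end{lemma}

\begin{proof}
If the right side vanishes, take $h=u$. Otherwise let $D(t)$ be the infimum of $\int_{B_t}\EE(\nabla u,\nabla h)$ over the $A_0$-solutions $h$ in $B_t$ with $0\le h\le M$. It is bounded by $\int_{B_1}|\nabla u|^p$.

Let $1/2\le s<t\le1$, and let $h_1$ be a competitor for $D(t)$. Split $B_{(s+t)/2}\setminus B_s$ into $m$ shells of equal width. One of them, $B_{s'}\setminus B_{s''}$, carries at most $1/m$ of $\int_{B_t}\EE(\nabla u,\nabla h_1)$. Let $h\in u+W_0^{1,p}(B_{s'})$ be the $A_0$-solution. In $B_{s''}$ we have $|\nabla h|\lesssim mM/(t-s)$. In the shell we have $|\nabla u|^p\lesssim M^p(t-s)^{-p}+\EE(\nabla u,\nabla h_1)$. Thus \eqref{comp} yields
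$$D(s)\le\frac Cm\,D(t)+\frac{Cm^pM^p}{(t-s)^p}\,\alpha(0,1)^2+CM\mu(B_1).$$
Fix $m\ge2C$ and iterate, as in \cite[Lemma 6.1]{Gi}.
\end{proof}

\section{Proof of Theorem \ref{t1} for subsolutions with linear growth}

Let $u\ge0$ be a subsolution in $O$ with Riesz measure $\mu$. Let $F\subset O$ be compact, let $\rho=\dist(\cdot,F)$, and let $r_0>0$ be so small that $\{\rho\le3r_0\}\subset O$. Choose Whitney balls $B_i=B(y_i,r_i)$, with $100r_i=\rho(y_i)<r_0$, such that the balls $\frac12B_i$ cover $\{0<\rho<r_0\}$ and the balls $90B_i$ have bounded overlap. Put
$$\alpha_i=\alpha(y_i,8r_i),\qquad\lambda_i=r_i^{-1}\sup_{8B_i}u .$$

\begin{propo}\label{prop}
Suppose that $\HH^n(F)<\infty$, $\mu(F)>0$, $\mu|_F\ll\HH^n$, and $u\le L\rho$ on $\{\rho\le2r_0\}$. Suppose also that
\begin{equation}\label{pack}
\sum_{i:\,\lambda_i\ge\lambda}\alpha_i^2r_i^n<\infty\qquad\text{for every }\lambda>0 .
\end{equation}
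Then $F$ meets some Lipschitz graph in a set of positive $\HH^n$ measure.
\end{propo}

In this section implicit constants may depend on $n,p,\Lambda,L$ and on the number $k_*$ defined below.

\subsection{Regularization}

Let $A_i=\fint_{8B_i}A$ and $\ve_i^2=\alpha_i^2+\mu(8B_i)/r_i^n$. Lemma \ref{lfreeze} gives an $A_i$-solution $h_i$ in $4B_i$, to which we add a constant so that $\int_{2B_i}(u-h_i)=0$. Then
\begin{equation}\label{hi}
\fint_{4B_i}\EE(\nabla u,\nabla h_i)\lesssim\ve_i^2,\qquad r_i^{-1}|h_i|+|\nabla h_i|\lesssim\lambda_i\lesssim1\quad\text{in }3B_i .
\end{equation}
Take a standard partition of unity $\psi_i\in C_c^\infty(B_i)$ and set
$$v=\sum_i\psi_ih_i,\qquad\bar A=\sum_i\psi_iA_i ,$$
with $v=0$ on $F$. Near $F$, the function $v$ is Lipschitz, $|v|\lesssim\rho$, and $v$ is $C^1$ off $F$.

By \eqref{pack} there is a nondecreasing function $\gamma$, positive on $(0,\infty)$, such that the measure
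$$\mm=\mu|_{\{0<\rho\le2r_0\}}+\sum_i\gamma(\lambda_i)\,\alpha_i^2r_i^n\,\delta_{y_i}$$
is finite. It collects all our errors. Note that $\mm(F)=0$.

\subsection{Blow-ups and the extremal flux}

Rescaling by $(x,s)$ means replacing $u,v,\rho,h_i$ by $s^{-1}u(x+s\,\cdot)$ and so on, and $\bar A$ by $\bar A(x+s\,\cdot)$; measures are transported and divided by $s^n$. A sequence $(x^j,s_j)$ is \emph{admissible} if
$$s_j\to0,\qquad\rho(x^j)=O(s_j),\qquad\mm(B(x^j,Rs_j))=o(s_j^n)\ \text{ for every }R.$$
The rescaled objects carry a superscript $j$.

\begin{lemma}\label{lblow}
Every admissible sequence has a subsequence along which $v^j\to w$ locally uniformly and $u^j\to w$ in $L^p_{\rm loc}$. On $\{w>0\}$ there is a locally constant matrix function $A_w$, and $w$ solves the equation with coefficients $A_w$ there. On compact subsets of $\{w>0\}$:
\begin{itemize}
\item $\rho^j\to\dist(\cdot,\{w=0\})$ uniformly, and $\bar A^j\to A_w$ and $v^j\to w$ in $C^1$;
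\item $v^j\to w$ in $C^2$ where $\nabla w\ne0$;
\item for the Whitney balls meeting the compact set, $\ve_i\to0$ and $h_i-w\to0$ in $C^1(2B_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $v^j\to w$ and $\rho^j\to\rho^\infty$ locally uniformly, that $\bar A^j$ converges locally uniformly off $F^\infty=\{\rho^\infty=0\}$, and, by Caccioppoli's inequality, that $u^j\to u^\infty$ in $L^p_{\rm loc}$. Both $w$ and $u^\infty$ vanish on $F^\infty$.

Consider rescaled Whitney balls converging to a ball $B$ of positive radius. If $\lambda_i\to0$, then $u^\infty=0$ in $2B$ and $h_i\to0$ in $C^1(2B)$. If $\lambda_i$ stays away from $0$, admissibility gives $\ve_i\to0$. Then, by \eqref{hi} and Poincar\'e's inequality, $h_i\to u^\infty$ in $C^1(2B)$. Also the rescaled $A$ is asymptotic in $L^2(2B)$ to the constant $A_i$, and $u^\infty$ solves in $2B$ the equation with the limiting constant matrix.

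Hence $w=u^\infty\ge0$. By Harnack's inequality, on each component of $\R^N\setminus F^\infty$ either $w\equiv0$ or $w>0$. On components of the second kind only the second case above occurs. The lemma follows, using Schauder estimates for the $C^2$ convergence.
\end{proof}

Let $\WW$ be the family of all these limits $w$, each with its matrix function $A_w$. They are uniformly Lipschitz. By a diagonal argument, if $w^m\in\WW$, $z^m\in\partial\{w^m>0\}$ and $0<t_m\le1$, then a subsequence of $t_m^{-1}w^m(z^m+t_m\,\cdot)$ converges to an element of $\WW$, and the matrix functions converge on its positivity set.

Define the \emph{normal flux}
$$k(A,\xi)=\ba(A,\xi)\cdot\frac{\xi}{|\xi|}\approx|\xi|^{p-1}.$$
Let $k_*$ be the supremum of $k(A_0,\xi)$ over all $w\in\WW$ and $\xi\ne0$ such that $w(0)=0$ and $w(x)\ge\xi\cdot x$ for all $x$. Here $A_0$ is the value of $A_w$ on $\{\xi\cdot x>0\}$. Blowing up at $z$, we see that
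\begin{equation}\label{visc}
k(A_0,\nabla\phi(z))\le k_*
\end{equation}
whenever $w\in\WW$, $\phi\in C^1$, $\phi(z)=w(z)=0$, $\nabla\phi(z)\ne0$, and, near $z$, $\phi\le w$ and $A_w=A_0$ on $\{\phi>0\}$.

\begin{lemma}\label{lext}
We have $0<k_*<\infty$. There are $w\in\WW$, $\xi_0$ and $A_0$, with $k(A_0,\xi_0)=k_*$, such that $w(x)=\xi_0\cdot x$ and $A_w=A_0$ on $\{\xi_0\cdot x>0\}$.
\end{lemma}

\begin{proof}
Since $\mm(F)=0$, $\mu|_F\ll\HH^n$ and $\HH^n(F)<\infty$, at $\mu$-a.e.\ $x\in F$ the upper $n$-density of $\mm$ is zero and that of $\mu$ is positive \cite[Theorem 6.9]{Ma}. Blowing up at such a point and using \eqref{cacc}, we get $w\in\WW$ with $w\not\equiv0$ and $w(0)=0$.

Take a ball $B(y,R)\subset\{w>0\}$ with a zero of $w$ on its boundary, and let $\phi=e^{-M|x-y|^2}-e^{-MR^2}$. For large $M$ we have $D_\xi\ba(A_0,\zeta):\nabla^2\phi>0$ in $\{R/2\le|x-y|\le R\}$, for all $\zeta\ne0$ and all $A_0$. By comparison, $w\ge c\phi$ for $|x-y|\ge R/2$. So $k_*>0$ by \eqref{visc}. The Lipschitz bound gives $k_*<\infty$, and by compactness the supremum is attained by some $w,\xi_0,A_0$.

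In the half-space, $w-\xi_0\cdot x\ge0$ solves a linear divergence form equation with coefficients
\begin{equation}\label{lin}
\int_0^1D_\xi\ba\big(A_0,\xi_0+t(\nabla w-\xi_0)\big)\,dt ,
\end{equation}
which are uniformly elliptic. If it is not identically zero, it is positive. Take $\phi$ as above with $y=\xi_0/|\xi_0|$ and $R=1$. For small $c>0$, comparison gives $w\ge\xi_0\cdot x+c\phi$ near $0$. The gradient of the right side at $0$ is $(1+c')\xi_0$ with $c'>0$, contrary to \eqref{visc}.
\end{proof}

\subsection{The linearized problem}

\begin{lemma}\label{llin}
Let $\LL=\sum a_{il}\partial_i\partial_l$ have constant coefficients and ellipticity constants $\approx1$, and let $|b|\approx b_N\approx1$. Let $g\gtrsim-1$ be lower semicontinuous in $B(0,1)$, with $g=\infty$ for $x_N<0$, $\LL g=0$ for $x_N>0$, and $g(e_N/2)\lesssim1$. Assume that $b\cdot\nabla\phi(x)\le0$ whenever $\phi$ is smooth and $g-\phi$ has a finite local minimum at a point $x$ with $x_N=0$. Then, for $|x|\le c$ and $0<t\le c$,
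\begin{align}
b\cdot\nabla g(x)&\le Cx_N&&\text{if }x_N>0,\label{l1}\\
g(x)&\ge g(x+tb)-Ct(x_N+t)&&\text{if }x_N\ge0 .\label{l2}
\end{align}
\end{lemma}

\begin{proof}
After a shear and a normalization we may assume that $g\ge0$, $b=e_N$ and $\LL=(\partial_N+\beta\cdot\nabla')\partial_N+\LL'$, where $\LL'$ acts in $x'$. We work in a fixed small cylinder about $0$. By the Poisson representation and Harnack's inequality, $\int g(x',t)\,dx'\lesssim1$ there, uniformly in $t>0$.

Let $g^s(x)=\min_z\big(g(z)+|z-x|^2/s\big)$, the minimum being taken over a larger closed cylinder. As $s\downarrow0$, $g^s\uparrow g$, and the minimizers $z$ tend to $x$ uniformly for $x_N\ge0$. If $x_N>0$ then $z_N>0$, since otherwise $\phi=-|\cdot-x|^2/s$ violates the hypothesis at $z$. So at each point with $x_N>0$ the Lipschitz function $g^s$ is touched from above by a translate of $g$ plus a constant. Therefore $\LL g^s\le0$ there. Also
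$$\partial_Ng^s=2(x_N-z_N)/s\le2x_N/s\qquad\text{a.e.}$$

For a test function $\varphi(x')\ge0$, put $q(t)=\int\varphi(x'-t\beta)\,\partial_Ng^s(x',t)\,dx'$. Then $q(t)\lesssim_\varphi t/s$ and, in the sense of distributions,
$$q'(t)\le-\int(\LL'\varphi)(x'-t\beta)\,g^s(x',t)\,dx'\lesssim\|\varphi\|_{C^2}.$$
Hence $q(t)\lesssim t\|\varphi\|_{C^2}$. Letting $s\to0$ and translating $\varphi$, we obtain
\begin{equation}\label{weak}
\int\varphi(x')\,\partial_Ng(x',t)\,dx'\lesssim t\|\varphi\|_{C^2}.
\end{equation}

Fix $y$ near $0$ and $0<t<y_N/2$. Let $G$ and $\mathcal P$ be the Green function and the Poisson kernel of $\{x_N>t\}$ with pole $y$, and let $\zeta\ge0$ be a fixed cutoff equal to $1$ near $0$. Green's formula gives
$$\partial_Ng(y)=\int\zeta\mathcal P\,\partial_Ng(x',t)\,dx'+\int_{x_N>t}\partial_Ng\;[\LL,\zeta]G\,dx .$$
The first term is at most $C_yt$ by \eqref{weak}. On the support of $\nabla\zeta$, $G$ and its derivatives are $O(y_N)$. So the second term is $O(y_N)$, after an integration by parts in $x_N$. Letting $t\to0$ we get \eqref{l1}, and by integration \eqref{l2} for $x_N>0$.

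If $x_N=0$, then $g(x)\ge g^s(x)=\lim_{t\downarrow0}g^s(x+te_N)$. The minimizers for $x+te_N$ lie in the open half-space, so $g(x)\ge\liminf_{z\to x,\,z_N>0}g(z)$. Thus \eqref{l2} holds at $x$ as well.
\end{proof}

\subsection{The key lemma}

Where $\nabla v\ne0$, we write
$$\nu=\nabla v/|\nabla v|,\qquad k=k(\bar A,\nabla v),\qquad\Psi=k_*-k .$$
A point $y$ with $v(y)>0$ and $\nabla v(y)\neq0$ is \emph{$\delta$-flat} if, with $r=v(y)/|\nabla v(y)|$, we have $|\Psi(y)|\le\delta$, $\rho(y)\le2r$, and
$$v(x)\ge v(y)+\nabla v(y)\cdot(x-y)-\delta r\qquad\text{for }x\in B(y,3r).$$
It is \emph{$\tau$-quiet} if $0<v(y)<\tau$ and $\mm\big(\overline{B(y,v(y)/\tau)}\big)<\tau v(y)^n$. The quiet points form an open set.

\begin{lemma}[Key lemma]\label{lkey}
For each $K\ge2$ there are $\kappa\in(0,1/10)$ and $C_K$ such that, for every sufficiently small $\delta>0$, the following holds with $\eta=\kappa^{1/2}\delta$ and some $\tau>0$. Let $y$ be $\delta$-flat and $\tau$-quiet, and let $e$ be a unit vector with $|\nu(y)-e|\le1/4$. Then, along the ray $y-te$, $t\geq0$, the function $v$ decreases strictly until it reaches the value $\kappa v(y)$ at a point $z$. At $z$ we have:
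\begin{itemize}
\item[(a)] $\rho\approx v$, $|\nabla v|\approx1$ and $|\Psi|+v|\nabla^2v|+v|\nabla\bar A|\le C_K\delta$. If $z\in B_i$, then $\ve_i\le1$ and $|\nabla h_i-\nabla v(z)|\le|\nabla v(z)|/2$ in $2B_i$.
\item[(b)] $\Psi\ge-\eta$ and $v|\nabla\Psi|\lesssim\Psi+2\eta$.
\item[(c)] If $\Psi\le K\eta$ on the segment $[y,z]$, then $z$ is $\delta$-flat.
\end{itemize}
The implicit constants do not depend on $K$.
\end{lemma}

\begin{proof}
We fix $\kappa$ small, depending on $K$. If the lemma fails, there are $\delta_j\to0$ and, for each $j$, counterexamples with arbitrarily small $\tau$. As $\tau\to0$, the corresponding pairs $(y,r)$ form an admissible sequence. So for each $j$ we can choose a counterexample which, after rescaling by $(y,r)$, is as close as we please to some $w^j\in\WW$. We require all the convergences in Lemma \ref{lblow} to hold in $B(y,3)$ with error at most $\delta_j/j$. For those listed on $\{w^j>0\}$, we require this where $w^j\ge1/j$ and $|\nabla w^j|\ge1/j$.

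\smallskip\noindent\emph{Linearization.}
Choose coordinates in which $\nu(y)=e_N$, $y_N=1$, and the ray passes through $0$. Then $B:=B(0,3/2)\subset B(y,3)$. Let $A^j=A_{w^j}(y)$, and let $\xi^j$ be the positive multiple of $e_N$ with $k(A^j,\xi^j)=k_*$. We may assume that $y$, $A^j$ and $\xi^j$ converge, the last two to $A^\infty$ and $\xi$. Put
$$g^j=(w^j-\xi^j\cdot x)/\delta_j .$$
By flatness, $g^j\gtrsim-1$ in $B$ and $|g^j(y)|\lesssim1$. In $B\cap\{x_N>C\delta_j\}$ we have $w^j>0$ and $A_{w^j}=A^j$, and $g^j$ solves a uniformly elliptic equation as in \eqref{lin}. By Harnack's inequality, $g^j$ is locally bounded in $B^+=B\cap\{x_N>0\}$. The $C^{1,\gamma}$ estimates give $\nabla w^j\to\xi$ locally uniformly there. By Schauder estimates, a subsequence of $g^j$ converges in $C^2_{\rm loc}(B^+)$ to a solution $g$ of
$$\LL g:=D_\xi\ba(A^\infty,\xi):\nabla^2g=0 .$$
Let $b=\nabla_\xi k(A^\infty,\xi)$. Then $b\cdot\xi=(p-1)k_*$, so $b_N\approx|b|\approx1$. Moreover
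$$\Psi/\delta_j\to P:=-b\cdot\nabla g\qquad\text{in }C^1_{\rm loc}(B^+).$$
Extend $g$ to $B$ by $g(x)=\liminf_{j\to\infty,\,\tilde x\to x}g^j(\tilde x)$. Since $w^j\ge0$, we have $g=\infty$ for $x_N<0$.

\smallskip\noindent\emph{The boundary condition.}
Suppose that $g-\phi$ has a finite local minimum at $x^0$, with $x_N^0=0$ and $b\cdot\nabla\phi(x^0)>0$. Replace $\phi$ by $\phi-cx_N+Mx_N^2-|x-x^0|^4$, with $c$ small and $M$ large. Then the minimum is strict, $\LL\phi(x^0)>0$, and still $b\cdot\nabla\phi(x^0)>0$.

Along a subsequence, there are bounded constants $c_j$ such that $\phi^j=\xi^j\cdot x+\delta_j(\phi+c_j)$ touches $w^j$ from below, in a fixed cylinder about $x^0$, at points $\tilde x^j\to x^0$. In that cylinder $\{\phi^j>0\}$ is connected and meets $\{x_N>C\delta_j\}$, so $A_{w^j}=A^j$ on it. If $w^j(\tilde x^j)>0$, then $w^j$ is smooth near $\tilde x^j$, as its gradient does not vanish, and $\LL\phi(x^0)>0$ contradicts its equation for large $j$. If $w^j(\tilde x^j)=0$, then \eqref{visc} gives
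$$k\big(A^j,\xi^j+\delta_j\nabla\phi(\tilde x^j)\big)\le k(A^j,\xi^j),$$
which contradicts $b\cdot\nabla\phi(x^0)>0$. So Lemma \ref{llin} applies to $g$.

\smallskip\noindent\emph{Proof of \rm(a) \em and \rm(b).}
For large $j$ the point $z$ exists, and it tends to $\kappa y$. We claim that $\rho(z)\to\kappa$. The lower bound is clear. If $w^j>0$ on $B(z,\kappa')$ for a fixed $\kappa'>\kappa$, Harnack's inequality would bound $w^j(z-\kappa e_N)$ from below. But $w^j\to\xi\cdot x$ uniformly on $B^+$, by the Lipschitz bound. This proves the claim, and (a) follows from the convergences above and the interior bounds for $g$.

By \eqref{l1}, $P+Cx_N$ is a nonnegative solution of $\LL$ in $B^+\cap B(0,c)$. Hence $P(z)\ge-C\kappa$ and $\kappa|\nabla P(z)|\lesssim P(z)+2C\kappa$. As $2C\kappa<\kappa^{1/2}$, this gives (b) for large $j$.

\smallskip\noindent\emph{Proof of \rm(c).}
Now $P(ty)\le\vartheta:=K\kappa^{1/2}$ for $\kappa\le t\le1$. Let $R=\{|x|\le C\kappa,\ x_N\ge c\kappa\}$, with constants such that $R$ contains $z$ and all points $x+\kappa b$ with $x\in B(z,4\kappa)$, $x_N\ge0$. For $x\in R$ and $0\le t\le c'$, Harnack's inequality for $P+Cx_N$ gives
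$$|\nabla^2P(x+tb)|\lesssim\frac{\vartheta+\kappa+t}{(\kappa+t)^2}.$$
Therefore, on $R$,
$$|\nabla^2g(x)|=\Big|\nabla^2g(x+c'b)+\int_0^{c'}\nabla^2P(x+tb)\,dt\Big|\lesssim\frac\vartheta\kappa+\log\frac1\kappa .$$
By \eqref{l2} and Taylor's formula in the convex set $R$, for $x\in B(z,4\kappa)$ with $x_N\geq0$,
$$g(x)\ge g(x+\kappa b)-C\kappa^2\ge g(z)+\nabla g(z)\cdot(x-z)-\kappa P(z)-C\kappa\Big(\vartheta+\kappa\log\frac1\kappa\Big).$$
For small $\kappa$ this gives $g(x)\ge g(z)+\nabla g(z)\cdot(x-z)-\kappa/2$, which is trivial for $x_N<0$. Since $v(z)/|\nabla v(z)|\to\kappa$, $\rho(z)\to\kappa$ and $|\Psi(z)|\le\vartheta\delta_j$, the point $z$ is $\delta_j$-flat for large $j$.

Thus our counterexamples satisfy the lemma for large $j$, a contradiction.
\end{proof}

\subsection{The stopping time region}

We will take $K$ large, then $\delta$ small, then $\tau$ small as in the key lemma. Take an admissible sequence which produces the limit in Lemma \ref{lext}, and rescale by its $j$-th term. Rotate so that $\xi_0$ is a positive multiple of $e:=e_N$. From now on $o(1)$ denotes a quantity tending to $0$ as $j\to\infty$, with $K,\delta,\tau$ fixed. In particular $\mm(B(0,R))=o(1)$ for each $R$. For large $j$, all points of the slab
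$$|x'|\le3,\qquad\kappa\delta/2\le\xi_0\cdot x\le2\delta/\kappa$$
are $\delta$-flat and $\tau$-quiet, and $|\Psi|+|\nu-e|=o(1)$ there.

On each vertical line with $|x'|\le3$, start at the point of the slab where $v=\delta/\kappa$ and move down. Stop at the first point where $v=0$, or where one of the following occurs:
$$\text{(A) }\Psi\ge K\eta,\qquad\text{(B) }|\nu-e|\ge1/4,\qquad\text{(C) the point is not $\tau$-quiet.}$$
Let $s(x')\le\kappa\delta$ be the value of $v$ at the stopping point. Apply the key lemma inductively to the ranges $\kappa^{m+1}\delta\le v\le\kappa^m\delta$. Part (c) shows that all points above the stopping point are $\delta$-flat. Hence \emph{\rm(a) \em and \rm(b) \em hold at all points of the line with $s(x')\le v\le\delta$ and $v>0$.} At these points $\partial_ev\approx1$ and $|\nabla'v|\le\partial_ev$. If $s(x')=0$, the stopping point belongs to $F$, because $\rho\approx v$.

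Not stopping is an open condition, so $(x',v)$ is a system of coordinates on the region above the stopping points. For a small constant $c_1$, define the $c_1$-Lipschitz function
$$d(x')=\sup_{|z'|\le3}\big(s(z')-c_1|x'-z'|\big)_+ ,$$
and let $\DD$ be the part of that region where $|x'|<3$ and $d(x')<v<\delta$. In $\DD$ we write
$$J=\ba(\bar A,\nabla v),\quad f=\dv J,\quad S=\nabla^2v,\quad a=D_\xi\ba(\bar A,\nabla v),$$
and
$$\Theta(x)=\sum_{i:\,x\in B_i}\Big(\ve_i+|A(x)-A_i|+\EE(\nabla u(x),\nabla h_i(x))^{1/2}\Big).$$
By (a) and \eqref{hi}, $\lambda_i\gtrsim1$ for the balls that meet $\DD$. The definition of $\mm$ therefore gives
\begin{equation}\label{small}
\int_\DD\frac{\Theta^2}v\,dx+\mu(\DD)=o(1).
\end{equation}

\begin{lemma}\label{lglue}
In $\DD$, the function $v$ is smooth and
$$v|\nabla\bar A|+v^2|\nabla^2\bar A|+v|f|+v^2|\nabla f|\lesssim\Theta,\qquad|J-\ba(A,\nabla u)|\lesssim\Theta+\Theta^2 .$$
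\end{lemma}

\begin{proof}
Let $x\in\DD\cap B_i\cap B_l$. By (a), $|\nabla h_i|\approx1$ in $2B_i$. So, with $\EE=\EE(\nabla u,\nabla h_i)$,
$$|\nabla u-\nabla h_i|+|\ba(A,\nabla u)-\ba(A,\nabla h_i)|\lesssim\EE^{1/2}+\EE\qquad\text{in }2B_i .$$
Poincar\'e's inequality yields $\fint_{2B_i}|u-h_i|\lesssim\ve_ir_i$, and likewise for $l$. Also $|A_i-A_l|\lesssim\ve_i+\ve_l$.

In $B(x,r_i/2)$ the functions $h_i$ and $h_l$ are smooth, and both gradients are within $|\nabla v(x)|/2$ of $\nabla v(x)$. Hence $h_i-h_l$ solves a linear elliptic equation with smooth coefficients and a smooth right side of size $|A_i-A_l|/r_i$, all with scale invariant bounds. So $r_i^{m-1}|\nabla^m(h_i-h_l)(x)|\lesssim\ve_i+\ve_l$ for $0\le m\le3$. Summing with the partition of unity, we bound $v-h_i$ and $\bar A-A_i$ at $x$, together with their derivatives. Since $\dv\ba(A_i,\nabla h_i)=0$, the lemma follows.
\end{proof}

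\subsection{Integration by parts}

Let $0<t_1<\kappa\delta$ and $d_1=\max(d,t_1)$. All the estimates below are uniform in $t_1$. Let $\zeta(t)=\min((t-2)_+,1)$, and let $0\le\varphi(x')\le1$ be a cutoff equal to $1$ for $|x'|\le2$ and to $0$ for $|x'|\ge5/2$. Put
$$\chi=\varphi(x')\,\zeta(v/d_1)\,\big(1-\zeta(4v/\delta)\big),\qquad\cS=\int\chi v|S|^2 .$$
The function $\chi$ is Lipschitz and compactly supported in $\DD$, so $\cS<\infty$. Moreover $|\nabla\chi|\lesssim1/v$ and $\int|\nabla\chi|\lesssim1$.

Let $\sigma$ be the measure $\varphi\,d_1^{-1}dx$ restricted to $\DD\cap\{2d_1<v<3d_1\}$. On this set $J\cdot\nabla(v/d_1)\approx1/d_1$, if $c_1$ is small. Hence, for $H\ge0$,
\begin{equation}\label{sigma}
\int H\,d\sigma\le C\int H\,J\cdot\nabla\chi+C\sup_{\DD\cap\{v\ge\delta/2\}}H+C\delta\sup_\DD H .
\end{equation}

The next identity is where the square in \eqref{dini} comes from. It depends on $H$ being a function of $q=(k,\nu)$ alone. We regard such an $H$ also as a function of $(A,\xi)$ and, through $(\bar A,\nabla v)$, of $x$. We write $DH$ for its gradient in $q$, $\nabla H$ for its gradient in $x$, and
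$$Q_H=\sum_{l,m}H_{q_lq_m}\,a\nabla q_l\cdot\nabla q_m .$$

\begin{lemma}\label{lid}
If $H$ is smooth, with two derivatives bounded on the range of $q$ independently of $j$, then
$$(p-1)\int HJ\cdot\nabla\chi=\int\chi vQ_H+O\Big(\int\chi v|DH||S|^2+\int v|\nabla H||\nabla\chi|\Big)+o(1)(1+\cS).$$
The constant in $O(\cdot)$ does not depend on $H$ or $K$.
\end{lemma}

\begin{proof}
Write $\xi=\nabla v$, let $\beta$ run over the entries of $A$, and sum over repeated indices. The chain rule gives
$$(p-1)J\cdot\nabla H-H_{\xi_m}\,\xi\cdot\partial_mJ=c_0\cdot\nabla H+c_\beta\cdot\nabla\bar A_\beta ,$$
where
$$c_0=(p-1)J-a^T\xi,\qquad c_\beta=H_{A_\beta}\,a^T\xi-(\xi\cdot\ba_{A_\beta})\,H_\xi .$$
All these vectors are orthogonal to $\xi$. For $c_0$ this follows from Euler's identity $a\xi=(p-1)J$. For $c_\beta$, note that $\nu$ is $0$-homogeneous and independent of $A$, so that
$$H_{A_\beta}=H_k\,\frac{\xi\cdot\ba_{A_\beta}}{|\xi|},\qquad H_\xi\cdot\xi=(p-1)H_k\,\frac{J\cdot\xi}{|\xi|}.$$

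For $c\perp\xi$ and a function $g$, let
$$Y(c,g)=|\xi|^{-2}\big((c\cdot\nabla g)\,\xi-(\xi\cdot\nabla g)\,c\big).$$
Then $Y\cdot\xi=c\cdot\nabla g$. Since $Y$ is an antisymmetric matrix applied to $\nabla g$, its divergence contains no second derivatives of $g$. Set
$$X=H_{\xi_m}\partial_mJ-fH_\xi+Y(c_0,H)+Y(c_\beta,\bar A_\beta).$$
Then $X\cdot\xi=(p-1)J\cdot\nabla H-fH_\xi\cdot\xi$. With $V=(p-1)H+H_\xi\cdot\xi$, it follows that
$$\dv\big((p-1)HJ-vX\big)=Vf-v\dv X ,$$
and therefore
\begin{equation}\label{ibp}
(p-1)\int HJ\cdot\nabla\chi=\int\chi v\dv X+\int vX\cdot\nabla\chi-\int\chi Vf .
\end{equation}

By Lemma \ref{lglue}, $H_{\xi_m}\partial_mJ=a\nabla H+O_H(\Theta/v)$, so $|X|\lesssim|\nabla H|+C_H\Theta/v$. In $\dv X$ the terms containing $\nabla f$ cancel, and we get
\begin{align*}
\dv X&=\partial_i(H_{\xi_m})\,\partial_mJ_i-f\dv H_\xi+\dv Y(c_0,H)+\dv Y(c_\beta,\bar A_\beta)\\
&=Q_H+O(|DH||S|^2)+O_H\big(\Theta|S|/v+\Theta^2/v^2\big).
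\end{align*}
By \eqref{small} and the Cauchy--Schwarz inequality, the terms containing $\Theta$ contribute $o(1)(1+\cS)$ to \eqref{ibp}. Finally,
$$\int\chi Vf=\int\chi V\,d\mu-\int\big(J-\ba(A,\nabla u)\big)\cdot\nabla(\chi V).$$
Here $|\nabla(\chi V)|\lesssim_H\min\big(1/v,\,|\nabla\chi|+\chi|S|+\Theta/v\big)$. So this too is $o(1)(1+\cS)$, by Lemma \ref{lglue} and \eqref{small}.
\end{proof}

\begin{lemma}\label{lsq}
If $\delta$ is small and $j$ is large, then $\cS\le C_K\delta^2$.
\end{lemma}

\begin{proof}
Take $H=\Psi^2$ in Lemma \ref{lid}. Then $Q_H=2a\nabla k\cdot\nabla k$, while $H+v|\nabla H|\le C_K\delta^2$ and $|DH|\le C_K\delta$. Thus
\begin{equation}\label{gradk}
\int\chi v|\nabla k|^2\le C_K\delta^2+C_K\delta\,\cS+o(1)(1+\cS).
\end{equation}

To pass from $\nabla k$ to $S$ we use a Rellich identity. Let $\phi=\partial_mv$ and $b=\nabla_\xi k(\bar A,\nabla v)$, and let $a^s$ be the symmetric part of $a$. Differentiating $f=\dv J$ and using Lemma \ref{lglue}, we find $a^s:\nabla^2\phi=O(|S|^2+\Theta/v^2)$. Hence the field
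$$T=(a^s\nabla\phi\cdot\nabla\phi)\,b-2(b\cdot\nabla\phi)\,a^s\nabla\phi$$
satisfies $|\dv T|\lesssim|S|^3+\Theta|S|/v^2$. Since $b\cdot\nabla v=(p-1)k\approx1$ and $b\cdot\nabla\phi=\partial_mk+O(\Theta/v)$,
$$T\cdot\nabla v\ge c|\nabla\phi|^2-C|\nabla k|^2-C\Theta^2/v^2 .$$
Now use $\int\dv(\chi v^2T)=0$ and $v|S|\le C_K\delta$, and sum over $m$. This gives
$$\cS\lesssim\int\chi v|\nabla k|^2+C_K\delta^2+C_K\delta\,\cS+o(1)(1+\cS).$$
Insert \eqref{gradk} and absorb the terms containing $\cS$.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop}}

Apply Lemma \ref{lid} and \eqref{sigma} to
$$H_1=\log(2+\Psi/\eta).$$
By (b), in $\DD$ we have $0\le H_1\le\log(2+K)$, $|DH_1|\le1/\eta$ and $v|\nabla H_1|\lesssim1$. By concavity, $Q_{H_1}\le0$. For $v\ge\delta/2$ we have $H_1=\log2+o(1)$. So, if $\delta$ is small and $j$ is large,
\begin{equation}\label{e1}
\int H_1\,d\sigma\lesssim1+C_K\delta^2/\eta+\delta\log(2+K)+o(1)\lesssim1 ,
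\end{equation}
with a constant independent of $K$. In the same way, $H_2=|\nu-e|^2$ gives
\begin{equation}\label{e2}
\int H_2\,d\sigma\le C_K\delta .
\end{equation}

We now estimate the measure of $Z=\{|x'|\le1:d(x')>0\}$. Given $x'\in Z$, choose $z'$ with $s(z')-c_1|x'-z'|\ge d(x')/2$. Then
$$|x'-z'|<s(z')/c_1,\qquad s(z')\le d(z')\le2s(z').$$
By Vitali's lemma, there are such points $z'_l$ for which the balls $B(z_l',s_l/c_1)\subset\R^n$, $s_l=s(z'_l)$, are disjoint and $|Z|\lesssim\sum s_l^n$. It is enough to bound every finite part of this sum, so we may assume $t_1<s_l/2$ for all $l$.

Let $R_l$ be the part of $\DD$ where $|x'-z_l'|<s_l/2$ and $2d<v<3d$. These sets are disjoint and $\sigma(R_l)\approx s_l^n$. Each point of $R_l$ can be joined to the stopping point above $z_l'$ by a path of length $\lesssim s_l$ along which $v\approx s_l$ and (a), (b) hold: go up to the level $v=9s_l$, across, and down. We distinguish the three reasons for stopping.
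\begin{itemize}
\item In case (A), $H_1\ge\log K-C$ on $R_l$, because $v|\nabla H_1|\lesssim1$. By \eqref{e1}, these indices contribute at most $C/\log K$ to $\sum s_l^n$.
\item In case (B), $H_2\ge1/64$ on $R_l$, because $v|\nabla\nu|\le C_K\delta$. By \eqref{e2}, these contribute at most $C_K\delta$.
\item In case (C), the closed ball of radius $s_l/\tau$ about the stopping point has $\mm$-measure at least $\tau s_l^n$. Applying Vitali's lemma to these balls and projecting to $\R^n$, we bound the contribution by $C\tau^{-n-1}\mm(B(0,10/\tau))=o(1)$.
\end{itemize}
So $G=\{|x'|\le1:d(x')=0\}$ has positive measure, if $K$ is large, $\delta$ is small and $j$ is large.

For $x'\in G$ the stopping point $y(x')$ belongs to $F$. Let $x',z'\in G$ with $t=|x'-z'|<\delta/2$. On the segment $[x',z']$ we have $d\le c_1t$. So the level set $\{v=2t\}$ over this segment is a curve in $\DD$ of slope at most $1$. Its endpoints lie within $Ct$ of $y(x')$ and $y(z')$. Hence $|y(x')-y(z')|\lesssim|x'-z'|$, and $F$ contains a Lipschitz graph over a set of positive measure. \qed

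\section{Proof of Theorems \ref{t1} and \ref{t3} for a general open set}

Suppose that $\omega|_E$ is not rectifiable. Then $E$ contains a purely $n$-unrectifiable Borel set $E'$ with $\omega(E')>0$. The function $u$ vanishes quasi-everywhere off $\Omega$, and sets of zero $p$-capacity are $\HH^n$-null \cite{HKM}. Also, the upper $n$-density of $\omega$ is finite $\HH^n$-a.e. So at $\omega$-a.e.\ $x\in E'$ we have $u(x)=0$ and $\omega(B(x,r))=O(r^n)$ as $r\to0$, whence $W^\omega(x,r)=O(r)$.

At such a point, $M(r)=\sup_{B(x,r)}u$ is $O(r)$. Indeed, otherwise the record values of $4^mM(4^{-m})$ give radii $r\to0$ with $M(4r)\le4M(r)$ and $M(r)/r\to\infty$, contrary to Lemma \ref{lwolff}. Thus there are $L$, $r_1$ and a compact set $F_1\subset E'$, with $\omega(F_1)>0$, such that
\begin{equation}\label{unif}
\omega(B(x,r))\le Lr^n,\qquad\sup_{B(x,r)}u\le Lr\qquad\text{for }x\in F_1,\ 0<r\le r_1 .
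\end{equation}
It suffices to find a compact set $F\subset F_1$, with $\omega(F)>0$, which satisfies \eqref{pack} for some small $r_0$. Proposition \ref{prop} then contradicts the choice of $E'$.

\subsection{The square Dini case}

We may assume that the integral in \eqref{dini} is at most $L$ on $F_1$. By Lebesgue differentiation and Egorov's theorem, there is a compact set $F\subset F_1$, with $\omega(F)>0$, such that $\omega(B(x,r))\le2\,\omega(B(x,r)\cap F_1)$ for $x\in F$ and $r\le r_2$. Take $r_0\ll\min(r_1,r_2,1)$.

Suppose that $\lambda_i\ge\lambda$. Let $x\in F$ be nearest to $y_i$ and let $t=200r_i$. Lemma \ref{lwolff} and \eqref{unif} give $W^\omega(x,4t)\gtrsim_\lambda t$. In view of the first bound in \eqref{unif}, this forces $\omega(B(x,4t))\gtrsim_\lambda t^n$. For $z\in B(x,4t)$ and $5t\le s\le10t$ we have $\alpha_i\lesssim\alpha(z,s)$. So
$$\alpha_i^2r_i^n\lesssim_\lambda\int_{F_1\cap B(x,4t)}\int_{5t}^{10t}\alpha(z,s)^2\,\frac{ds}s\,d\omega(z).$$
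Each pair $(z,s)$ occurs for boundedly many $i$. Summing, we get \eqref{pack}. This proves Theorem \ref{t1}. \qed

\subsection{The CDC case}

Take $F=F_1$ and $r_0\ll r_1$, and suppose that $\lambda_i\ge\lambda$. If $50B_i$ does not meet $\pom$, then it lies in $\Omega$. For $y\in B_i$ we then have $d_\Omega(y)\approx r_i$ and $\alpha_i\lesssim\alpha(y,d_\Omega(y)/2)$. By hypothesis, these indices make a finite contribution to \eqref{pack}.

Suppose instead that there is $z\in50B_i\cap\pom$. Rescale so that $r_i=1$, and let $h\in u+W_0^{1,p}(80B_i)$ solve \eqref{eq}. By Harnack's inequality, $h\gtrsim\lambda$ in $60B_i$. But $u=0$ quasi-everywhere on $\overline{B(z,1)}\setminus\Omega$. So the CDC gives $\|\nabla(h-u)\|_p\gtrsim\lambda$, and \eqref{comp} gives $\omega(80B_i)\gtrsim_\lambda r_i^n$. Since $\alpha_i\lesssim1$ and the balls $80B_i$ have bounded overlap, these indices also make a finite contribution. This proves Theorem \ref{t3}. \qed

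\section{Proof of Theorem \ref{t2}}

We first treat $n=1$ and identify $\R^2$ with $\mathbb C$. Let $M$ be a large integer and $r_j=M^{-j}$. For a small $c_0>0$, chosen after $M$, put
$$\theta_j=c_0\min\big(\theta(r_j^2),(j+1)^{-1/2}\big),\qquad j\ge0 .$$
Then $M^{-1/2}\theta_j\le\theta_{j+1}\le\theta_j$, and $\sum\theta_j^2=\infty$ by Cauchy's condensation test.

\subsection{The curve}

Let $\phi(x)=\sin^6(\pi x)$, $\phi_j(x)=\phi'(x/r_j)$ and $m=\int_0^1(\phi')^2$. Start with $\gamma_0(x)=x$. On each $M$-adic interval $I$ of length $r_j$, with left endpoint $x_I$, set
$$\gamma_{j+1}(x)=\gamma_j(x)+a_I\,\gamma_j'(x_I)\,r_j\,\phi(x/r_j),\qquad a_I\in\{0,\theta_j,i\theta_j\}.$$
The curves $\gamma_j$ are $C^5$. By induction, $\gamma'_{j+1}/\gamma_j'=1+O(\theta_j)$ and $|\gamma_{j+1}''|\le C\theta_j|\gamma_{j+1}'|/r_j$, with absolute constants. So $\gamma_j'(x_I)/\gamma_j'(x)=1+O(M^{-1/2}\theta_j)$ on $I$. If $M$ is large and $c_0$ is small, it follows that
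\begin{equation}\label{incr}
\log\frac{|\gamma'_{j+1}|}{|\gamma_j'|}=\operatorname{Re}(a_I)\,\phi_j-\tfrac12\operatorname{Re}(a_I^2)\,\phi_j^2+R_j,\qquad|R_j|\le\frac m4|a_I|^2 .
\end{equation}
For $M>6$, both $(\phi_j)_j$ and $(\phi_j^2-m)_j$ are orthogonal sequences in $L^2(0,1)$.

We divide the generations into alternating \emph{up} and \emph{down} blocks. In an up block, $a_I=i\theta_j$ for all $I$. The increment \eqref{incr} is then at least
$$\tfrac12\theta_j^2(\phi_j^2-m)+\tfrac m4\theta_j^2.$$
We make the $l$-th up block so long that $\sum\theta_j^2\ge l$ over it. Since $\sum\theta_j^4\log^2(j+2)<\infty$, the Rademacher--Menshov theorem shows that the series $\sum\theta_j^2(\phi_j^2-m)$, taken over all up generations, converges a.e.

In a down block, $a_I=\theta_j$ if $|\gamma_j'(x_I)|>1$, and $a_I=0$ otherwise. In the first case $|\gamma_{j+1}'|\ge1/2$ on $I$, and the increment is at most
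$$\theta_j\phi_j-\tfrac12\theta_j^2(\phi_j^2-m)-\tfrac m4\theta_j^2.$$
In the second case $|\gamma'_j|\le2$ on $I$, and the increment is zero. Let $V=\sum\theta_j^2$ over the block. The sum over the block of the first two terms in the last display has $L^2$ norm $O(V^{1/2})$, while the third terms add up to $-mV/4$. By Chebyshev's inequality, we can make the $l$-th down block so long that the second case occurs at least once for all $x\in(0,1)$ outside a set of measure $2^{-l}$.

For a.e.\ $x$, the sums of consecutive up increments are bounded below, and their sum over the $l$-th up block tends to infinity. A nontrivial down step never ends below $1/2$. Together with the Borel--Cantelli lemma, this gives
\begin{equation}\label{osc}
0<\liminf_j|\gamma_j'(x)|\le2,\qquad\limsup_j|\gamma_j'(x)|=\infty\qquad\text{for a.e.\ }x .
\end{equation}

\subsection{The domain and the operator}

Let $\zeta\in C_c^\infty(-1,1)$ equal $1$ near $0$. For $z=x+iy$, put $f_0(z)=z$ and, for $x\in I$ as above,
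$$f_{j+1}(z)=f_j(z)+a_I\gamma_j'(x_I)\big(r_j\phi(x/r_j)+iy\,\phi_j(x)\big)\zeta(y/r_j).$$
On the real line, $f_j=\gamma_j$ and $\bar\partial f_j=0$. Summing a geometric series gives
$$|D^lf_{j+1}(z)|\le C\theta_j|\gamma_j'(x)|\,r_j^{1-l},\qquad l=2,3 .$$
Hence $|\partial f_{j+1}-\gamma_j'(x)|+|\bar\partial f_{j+1}|\le C\theta_j|\gamma_j'(x)|$ for $|y|\le r_j$, while $f_{j+1}=f_j$ for $|y|\ge r_j$.

So each $f_j$ is a proper local diffeomorphism, hence a diffeomorphism, and it is $2$-quasiconformal if $c_0$ is small. The uniform limit $f$ is therefore $2$-quasiconformal, commutes with $z\mapsto z+1$, and is the identity for $|y|\ge1$. In particular, $f$ is quasisymmetric and $|f(z)-f(z')|\gtrsim|z-z'|^2$ for $|z-z'|\le1$; see \cite{AIM}. From here on constants may depend on $M$ and $p$.

Let $\Omega=f(\{y>0\})$, $q=(p-2)/(p-1)$ and $\partial f=Re^{i\beta}$. In $\Omega$ define $u$, $\psi$ and $J$ by
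$$u\circ f=yR^q,\qquad\psi\circ f=x,\qquad J=i\nabla\psi .$$
Then $\dv J=0$ in $\Omega$. At the point $f(z)$,
$$\nabla u=R^{q-1}ie^{i\beta}(1+\eta_1),\qquad J=R^{-1}ie^{i\beta}(1+\eta_2).$$
Here $\eta_1,\eta_2$ are smooth functions of $\bar\partial f/\partial f$ and $y\nabla\log R$ which vanish when these do. Thus, for $r_{j+1}\le y\le r_j$,
$$|\eta_1|+|\eta_2|+r_j\big(|\nabla_z\eta_1|+|\nabla_z\eta_2|+|\nabla_z\beta|\big)\lesssim\theta_j .$$

Note that $(q-1)(p-1)=-1$. Put $\nu=\nabla u/|\nabla u|$ and $\tilde J=J/|\nabla u|^{p-1}$, so that $\tilde J=\nu+O(\theta_j)$. Define
$$b=(\tilde J\cdot\nu)^{\frac{2-p}p}\tilde J-\nu,\qquad A=I+b\otimes\nu+\nu\otimes b-(b\cdot\nu)\,\nu\otimes\nu .$$
Then $A$ is symmetric and $A\nu=\nu+b$, so $\ba(A,\nabla u)=J$. Moreover
$$|A\circ f-I|+r_j|\nabla(A\circ f)|\lesssim\theta_j\qquad\text{for }r_{j+1}\le y\le r_j,$$
and $A\circ f=I$ for $y\ge1$. Set $A=I$ and $u=0$ off $\Omega$. Since $\theta_j/r_j$ increases, for $|z-z'|\approx r_j$ we obtain
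$$|A(f(z))-A(f(z'))|\lesssim\theta_j\le c_0\,\theta(r_j^2)\lesssim c_0\,\theta(|f(z)-f(z')|).$$
For small $c_0$, $A$ is therefore elliptic and has modulus of continuity $\theta$.

For small $c_0$ we also have $R^q\lesssim y^{-1/2}$ when $y\le1$. So $u$ is continuous and vanishes on $\pom$, and $\int|\nabla u|^p\approx\iint R^q\,dx\,dy$ is locally finite. For a test function $\varphi$,
$$-\int_\Omega J\cdot\nabla\varphi=-\iint_{y>0}\partial_y(\varphi\circ f)\,dx\,dy=\int\varphi(f(x))\,dx .$$
Hence $\omega$ is the image of Lebesgue measure on the line under $f$.

\subsection{End of the proof}

If $x\in I$ and $|I|=r_j$, then $f=\gamma_j$ at the endpoints of $I$. The images of these endpoints are thus at distance $\approx r_j|\gamma_j'(x)|$. By quasisymmetry,
$$\frac{\omega(B(f(x),s))}s\approx\frac1{|\gamma_j'(x)|}\qquad\text{for }s\approx r_j|\gamma_j'(x)| .$$
By \eqref{osc}, at $\omega$-a.e.\ point the upper $1$-density of $\omega$ is positive and finite, and the lower $1$-density is zero.

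For $n\ge2$, replace $\Omega$ by $\Omega\times\R^{n-1}$ and $A$ by $A\oplus I$, and keep $u$ independent of the new variables. Then $\omega$ is replaced by its product with Lebesgue measure, and the same statement holds for $n$-densities.

Choose a compact set $E\subset f((0,1))\times(0,1)^{n-1}$, with $\omega(E)>0$, on which the lower density vanishes and the upper density lies between two positive constants. By \cite[Theorem 6.9]{Ma}, $\omega|_E\approx\HH^n|_E$, and so $0<\HH^n(E)<\infty$. On a rectifiable subset of $E$ of positive measure, the lower density would be positive almost everywhere. Hence $E$ is purely unrectifiable.

Finally, let $p=2$ and consider the bounded NTA domain $f(\{|z|<2,\ y>0\})\times(0,1)^{n-1}$. By the boundary Harnack principle \cite{JK,Ke}, its Green function $G$ is comparable to $u$ near $E$. So $Cu-G$ and $CG-u$ are nonnegative solutions which vanish on the boundary near $E$, and their Riesz measures are nonnegative. Thus its elliptic measure is comparable to $\omega$ on $E$. \qed

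\end{document}
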